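# Time reversal of translation flows: a dichotomy for every translation surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berk, Frączek and de la Rue proved that, in a non-hyperelliptic component of a stratum, the vertical flow is disjoint from its inverse for a dense $G_\delta$ set of surfaces. We prove that on every translation surface the flow is disjoint from its inverse either in almost every direction or in none. The second case occurs exactly when the surface has a circle factor or covers a centrally symmetric surface. Consequently their $G_\delta$ set has full Masur–Veech measure, and the same holds in every orbit closure in which the set is non-empty. We also prove disjointness from time rescalings.

## 1. Introduction

Let $X=(X,\omega)$ be a translation surface and $\phi^\theta$ its flow in direction $\theta$. Two probability-preserving flows are *disjoint* if their only joining is the product measure. Write $e(x)=\exp(2\pi i x)$.

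### Previous results

Berk, Frączek and de la Rue [BFR] proved that, in every non-hyperelliptic component of a stratum, the surfaces whose vertical flow is weakly mixing and disjoint from its inverse form a dense $G_\delta$ set. To my knowledge this is still the best result on the question. It gives no information about Masur–Veech measure, about proper orbit closures, or about a prescribed surface.

Disjointness of rescalings is known for some other surface flows, by Berk–Kanigowski [BK] and Berk–Ulcigrai [BU]. The latter treat typical locally Hamiltonian flows and rational rescalings of different absolute values, which excludes time reversal. Arana-Herrera, Chaika and Forni [ACF] classified the translation surfaces that are weakly mixing in almost every direction. We obtain the corresponding classification for the stronger property of disjointness from the inverse.

### New results

Let $\mathrm{Taut}(X)\subset H^1(X,\mathbb R)$ be the span of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. We use the following terms.

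- $X$ has a *circle factor* if $\mathrm{Taut}(X)$ contains a non-zero integer class. Equivalently, there is a non-constant affine map $X\to\mathbb R/\mathbb Z$.
- $X$ *covers* $(X',\omega')$ if $\omega=\pi^*\omega'$ for a holomorphic map $\pi$, possibly of degree one.
- $X$ is *symmetric* if it has a holomorphic automorphism $j$ with $j^*\omega=-\omega$.

**Theorem A.** For every translation surface $X$ the following are equivalent.

1. For some $\theta$, the flow $\phi^\theta$ is disjoint from its inverse.
2. For almost every $\theta$, the flow $\phi^\theta$ is weakly mixing and disjoint from its inverse.
3. $X$ has no circle factor and covers no symmetric surface.

**Theorem B.** Let $\mathcal M$ be an $SL(2,\mathbb R)$-orbit closure containing a surface that satisfies (3). The surfaces in $\mathcal M$ whose vertical flow is weakly mixing and disjoint from its inverse form a dense $G_\delta$ set **of full measure**. This applies to every non-hyperelliptic component of a stratum of genus at least two, with its Masur–Veech measure.

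By Theorem A, this set is empty in all other orbit closures.

**Theorem C.** If $X$ has no circle factor and $c\in\mathbb R\setminus\{0,1,-1\}$, then $(\phi^\theta_t)$ and $(\phi^\theta_{ct})$ are disjoint for almost every $\theta$.

Section 6 gives explicit billiard examples and an application to Möbius orthogonality.

### Method and credits

Section 3 proves disjointness for almost every surface in an orbit closure, using equidistribution of pairs of marked points. Section 5 shows that if the renormalized flows are nearly disjoint, a non-product joining of the original flows forces correlation with approximate circle factors. Section 4 rules out that correlation.

Several ideas have precedents. Approximate circle factors underlie the Veech criterion as used in [AF, CF, ACF], and the reduction to Galois conjugates of the tangent bundle appears in [ACF]. Frequency localization is modelled on the twisted integrals of [BS, Fo2]. Horocycle-invariant limit measures are used as in [CE1, BEW]. Section 3 compares return times of one flow with mixing times of the other, a familiar route to disjointness; compare [CE2].

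## 2. Preliminaries

All surfaces have area one. On a surface $Y$ write $\mu$ for area, $\Sigma$ for the zeros of $\omega$, $Y^\circ=Y\setminus\Sigma$, and $\mathrm{Per}(Y)\subset\mathbb C$ for the group of absolute periods. The vertical and horizontal flows are $\phi$ and $\psi$. Let $r_\theta$ be the rotations, and put
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.$$
We identify $gY$ with $Y$ as a topological measure space. The Hodge norm $|v|_Y$ of a real class is the $L^2$ norm of its harmonic representative. It satisfies $|v|_{gY}\le\|g\|\,|v|_Y$.

Fix $c\ne0$. On $Y\times Y$ put $\Phi_t=\phi_t\times\phi_{ct}$ and $\Psi_t=\psi_t\times\psi_{ct}$. A *$c$-joining* is a $\Phi$-invariant probability measure with both marginals $\mu$. Call $Y$ *$c$-disjoint* if $\mu\otimes\mu$ is the only one.

Call $(X,c)$ *admissible* if $X$ has no circle factor and either $c\notin\{0,\pm1\}$, or $c=-1$ and $X$ covers no symmetric surface.

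### Quoted results

**(F1)** [EM, EMM, CE1] The orbit closure $\mathcal M$ of any $X$ is an affine invariant submanifold. It carries an invariant probability measure $\nu$ of Lebesgue class and full support, ergodic for $g_t$. For almost every $\theta$, the orbit $g_tr_\theta X$ equidistributes for $\nu$ as $t\to+\infty$. Rotating by $\pi/2$ gives the same for $t\to-\infty$, and comparing asymptotic rays gives the forward statement for $g_th_sX$ and almost every $s$. These results also hold with marked points. The set $\mathcal M$ is embedded outside a closed invariant null set, whose complement we call $\mathcal M^{\rm reg}$.

**(F2)** [KMS; ACF, Theorem 1.1] On any surface, almost every direction has no saddle connection and is uniquely ergodic. If there is no circle factor, almost every direction is weakly mixing.

**(F3)** [Wr, Theorem 1.5; Fi, Corollary 1.3] Let $\mathbb V\subset H^1$ be the sum of the Galois conjugates of the projection of $T\mathcal M$ to absolute cohomology. It is a flat subbundle defined over $\mathbb Q$, it contains $\mathrm{Taut}$, and it has no zero Lyapunov exponent for $\nu$.

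**(F4)** [Fo1] The logarithm of the Hodge norm of a non-zero real class is subharmonic on each Teichmüller disc. Thus the mean over $\theta$ of $\log|v|_{g_tr_\theta Y}$ is at least $\log|v|_Y$.

**(F5)** [Mö, Theorem 2.6; AW, Lemma 3.3] If $Y$ is not a torus cover, there is a covering $\pi:Y\to Y_{\min}$ that factors through every translation covering with source $Y$. Two points identified by a covering from $Y$ to a half-translation surface have images in $Y_{\min}$ that are equal or exchanged by an involution $j$ negating the form. There is at most one such $j$.

**(F6)** [EFW; AW, Theorems 1.2 and 1.3] Suppose $Y$ is not a torus cover and has orbit closure $\mathcal M$. Then $Y$ has finitely many periodic points. Suppose $y,y'\in Y^\circ$ are not periodic and are not identified by any covering to a half-translation surface. Then the orbit closure of $(Y;y,y')$ is the space $\mathcal M^{(2)}$ of all twice-marked surfaces over $\mathcal M$. Its invariant measure is $\nu^{(2)}=\int\mu\otimes\mu\,d\nu$.

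### Elementary facts

The flows commute on rectangles free of singularities, so
$$\mu\{x:\phi_s\psi_hx\ne\psi_h\phi_sx\}\le C|s||h|.\tag{2.1}$$

When $Y_k\to Y$ in a stratum, we identify $Y_k$ with $Y$ by piecewise affine homeomorphisms whose derivatives tend to the identity. Call a bounded sequence $B_k\in L^2(Y_k)$ *equicontinuous* if
$$\lim_{h\to0}\sup_k\big(\|B_k\circ\phi_h-B_k\|+\|B_k\circ\psi_h-B_k\|\big)=0.$$

**Lemma 2.1.** Let $Y_k\to Y$.

(a) An equicontinuous sequence is precompact in $L^2(Y)$. In particular, $|B_k|^2$ is uniformly integrable.

(b) A weak limit $\lambda$ of $c$-joinings $\lambda_k$ on $Y_k$ is a $c$-joining. If $B_k\to B$ and $B_k'\to B'$ in $L^2$, then $\int B_k\otimes B_k'\,d\lambda_k\to\int B\otimes B'\,d\lambda$.

*Proof.* Away from $\Sigma$, part (a) is the Kolmogorov–Riesz theorem. A vertical segment of small fixed length $a$ spends time $O(r)$ in the $r$-neighbourhood $N_r$ of $\Sigma$. Averaging along the flow gives
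$$\|B_k1_{N_r}\|^2\le2\sup_{|h|\le a}\|B_k\circ\phi_h-B_k\|^2+Cra^{-1}\|B_k\|^2,$$
which excludes concentration at $\Sigma$.

For (b), the time-$t$ maps converge locally uniformly outside a closed $\mu$-null set, and the marginals converge to $\mu$. This gives invariance. For the last assertion, approximate $B$ and $B'$ by continuous functions. ∎

Let $\mathcal L(Y)$ be the set of real $1$-Lipschitz functions of mean zero that are bounded by $1$. Put
$$\delta(Y)=\sup\Big\{\Big|\int f_1\otimes f_2\,d\lambda\Big|:\ f_1,f_2\in\mathcal L(Y),\ \lambda\text{ a $c$-joining}\Big\}.$$
Then $Y$ is $c$-disjoint exactly when $\delta(Y)=0$. By Lemma 2.1 and Arzelà–Ascoli, $\delta$ is upper semicontinuous. Hence $c$-disjointness is a $G_\delta$ condition.

**Lemma 2.2.** If one surface in $\mathcal M$ has no circle factor, then $\nu$-almost every surface has none.

*Proof.* In a period chart, for a fixed integer class $n\neq0$, the condition $n\in\mathrm{Taut}$ is polynomial. If it holds on a set of positive measure, it holds identically. The projection of $T\mathcal M$ to absolute cohomology is then two-dimensional and contains $n$. So $\mathrm{Taut}$ is flat over $\mathcal M$, and every surface in $\mathcal M$ has a circle factor. ∎

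**Lemma 2.3.** If $(X,c)$ is admissible, no compact connected Riemann surface $\hat X$ has non-constant holomorphic maps $p_1,p_2:\hat X\to X$ with $p_2^*\omega=c\,p_1^*\omega$.

*Proof.* The surface $X$ is not a torus cover, since it has no circle factor. Neither is $(\hat X,p_1^*\omega)$, whose periods have finite index in $\mathrm{Per}(X)$. It covers both $(X,\omega)$ and $(X,\omega/c)$, so by (F5) these have isomorphic minimal quotients. Comparing areas gives $c^2=1$. If $c=-1$, then $X_{\min}$ is symmetric. Both cases contradict admissibility. ∎

## 3. Almost every surface in an orbit closure

**Theorem 3.1.** If an orbit closure $\mathcal M$ contains a surface $X$ with $(X,c)$ admissible, then $\nu$-almost every $Y\in\mathcal M$ is $c$-disjoint.

The equation $dz_2=c\,dz_1$ defines a foliation of $Y^\circ\times Y^\circ$. We give its leaves the flat structure of the first coordinate, so that $\Phi$ and $\Psi$ are their vertical and horizontal flows. For small $r$, the square
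$$Q_r(q)=\{\Phi_v\Psi_uq:|u|,|v|\le r\}$$
lies in the leaf through $q$.

**Lemma 3.2.** Suppose $\phi$ is ergodic on $Y$ and $g_{t_k}Y\to X$ for some $t_k\to+\infty$, where $(X,c)$ is admissible. Then every $c$-joining on $Y$ gives zero mass to every leaf.

*Proof.* Suppose a $c$-joining charges a leaf $L$. The first projection of $L$ is a local isometry, so the restriction to $L$ has a density with respect to area. This density is $\Phi$-invariant. A suitable superlevel set $Z\subset L$ is therefore invariant and has finite positive area.

Let $\lambda$ be normalized area on $Z$. Its marginals are invariant and absolutely continuous, so it is a $c$-joining. Since $\Psi$ preserves area on $L$,
$$\operatorname{area}(Z\,\triangle\,\Psi_hZ)\to0\qquad(h\to0).$$

Now view $\lambda$ on $g_{t_k}Y$. There $Z$ is $\Phi$-invariant and asymptotically $\Psi_h$-invariant, uniformly for $|h|\le1$. A subsequential limit $\lambda_\infty$ on $X\times X$ is thus invariant under both flows.

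With $\lambda$-probability at least $1/2$, both coordinates are a fixed distance from $\Sigma$ in $g_{t_k}Y$. For a small fixed $r$, the squares about such points are embedded. By asymptotic invariance and Fubini, one of these squares has at least half its area in $Z$, and hence has mass at least $2r^2/\operatorname{area}(Z)$. Passing to a limit of these squares, $\lambda_\infty$ charges a leaf $L_\infty$.

The restriction of $\lambda_\infty$ to $L_\infty$ is locally translation invariant, so it is a constant multiple of area. Thus $L_\infty$ has finite flat area. It meets each foliation box in finitely many plaques, so it is a closed analytic curve in $X^\circ\times X^\circ$.

Both marginals of the restriction are multiples of $\mu$, being absolutely continuous and invariant under both flows. So both projections of $L_\infty$ have almost everywhere constant finite multiplicity. Hence $L_\infty$ also has finite area in a smooth product metric. By Bishop's extension theorem [Bi], an analytic curve of finite area in the complement of an analytic set has analytic closure. Normalizing the closure of $L_\infty$ in $X\times X$ contradicts Lemma 2.3. ∎

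Let $Y$ be as in Lemma 3.2. Assume also that it is not a torus cover and that $\phi$ is uniquely ergodic without saddle connections. Then long vertical segments equidistribute uniformly.

Let $R\subset Y^\circ$ be a closed embedded rectangle, with coordinates $(u,v)$ measured from its lower left corner. The first return to its base is an interval exchange, with piecewise constant return time $b(u)$. For $x=(u,v)\in R$ define
$$\Theta(x,y)=\Phi_{b(u)}(x,y),\qquad\Lambda(x,y)=\pi(\psi_{-cu}y)\in Y_{\min}.$$
The map $\Theta$ preserves $v$. It also preserves the restriction of every $c$-joining to $R\times Y$. We ignore points where some iterate or its label $\Lambda$ is undefined; these form a null set for every $c$-joining.

**Lemma 3.3.** For each $\varepsilon>0$ there is $k$ such that, for every $q\in R\times Y$, no value occurs more than $\varepsilon k$ times among $\Lambda(\Theta^iq)$, $0\le i<k$.

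*Proof.* Otherwise, for every $k$ there are $q_k$ and $z_k\in Y$ such that
$$\Theta^iq_k=\big((u_i,v_k),\psi_{cu_i}z_k\big)$$
for at least $\varepsilon k/\deg\pi$ indices $i<k$. Let $\lambda_k$ be the uniform probability measure on the $\Phi$-orbit segment from $q_k$ to $\Theta^kq_k$. Its duration is comparable to $k$, and every limit of $\lambda_k$ is a $c$-joining.

For small $\rho$, at most $(C\rho+o(1))k$ indices have second coordinate within $\rho$ of $\Sigma$. Indeed, each such index contributes time $\rho/|c|$ in a set of area $O(\rho^2)$. Choose $\rho$ so that this removes at most half of our indices, and fix $r\ll\rho$.

A fixed proportion of the remaining $u_i$ lie in one interval of length $r$. If $q_k'$ is one of the corresponding points $\Theta^iq_k$, all the others have the form $\Psi_uq_k'$ with $|u|\le r$. Hence $\lambda_k(Q_r(q_k'))$ is bounded below. The points $q_k'$ stay in a compact subset of $Y^\circ\times Y^\circ$. So a limit joining charges a leaf, contradicting Lemma 3.2. ∎

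Let $C(y)$ be the countable set of points joined to $y$ by a path with holonomy in $c\,\mathrm{Per}(Y)$.

**Lemma 3.4.** For $\nu$-almost every $Y$, almost every $y\in Y$, and every $y'\in C(y)$ with $\pi y'\ne\pi y$, the orbit $g_{-t}(Y;y,y')$, $t\geq 0$, equidistributes for $\nu^{(2)}$.

*Proof.* Almost every $Y$ has dense orbit and, by Lemma 2.2, is not a torus cover. Fix such a $Y$. For all but countably many $y$, the set $C(y)$ contains no zero and no periodic point.

Suppose $\pi y'=j\pi y$ for some $y'\in C(y)$. Let $z$ be the holonomy of a path from a fixed base point of $Y_{\min}$ to $\pi y$. Since $j$ negates holonomy, $2z$ lies in a fixed coset of the countable group $\mathrm{Per}(Y_{\min})+c\,\mathrm{Per}(Y)$. This again concerns only countably many $y$.

For the remaining $y$, (F5) and (F6) show that each $(Y;y,y')$ in the statement has orbit closure $\mathcal M^{(2)}$. By (F1) and Fubini, the conclusion holds for $r_\theta Y$ for almost every $\theta$. Here we use that $C(y)$ is unchanged by rotation. Finally, $\nu$ is rotation invariant. ∎

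*Proof of Theorem 3.1.* On $\mathcal M^{(2)}$ define
$$W_T(Y;y,y')=\sup_{f\in\mathcal L(Y)}\Big|\frac1{2T}\int_{-T}^Tf(\phi_sy)f(\phi_sy')\,ds\Big|,$$
with value $1$ if either segment meets $\Sigma$. This function is bounded and upper semicontinuous. By (F2) and Lemma 2.2, $\phi\times\phi$ is ergodic on almost every $Y$. Since $\mathcal L(Y)$ is compact,
$$\int W_T\,d\nu^{(2)}\to0\qquad(T\to\infty).\tag{3.1}$$

Almost every $Y$ satisfies Lemmas 3.3 and 3.4; fix one. We show that $\delta(g_{-t}Y)\to0$ in Cesàro mean. Birkhoff's theorem then gives $\int\delta\,d\nu=0$, which proves the theorem.

Finitely many disjoint rectangles cover $Y$ up to arbitrarily small area. It therefore suffices to fix a rectangle $R$ and treat
$$I(t)=\sup\Big|\int_{R\times Y}f_1(x)f_2(y)\,d\lambda\Big|,$$
where the supremum is over $c$-joinings $\lambda$ and $f_1,f_2\in\mathcal L(g_{-t}Y)$. In the coordinates of $Y$, these functions are $e^{-t}$-Lipschitz along horizontal lines. All terms $o(1)$ below tend to zero as $t\to\infty$, uniformly in $\lambda,f_1,f_2$.

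Fix $\varepsilon$, take $k$ from Lemma 3.3, and write $\Theta^i(x,y)=(x_i,y_i)$. Then $f_1(x_i)=f_1(x)+o(1)$. Invariance under $\Theta$ and Cauchy–Schwarz give
$$\Big|\int_{R\times Y}f_1\otimes f_2\,d\lambda\Big|^2\le\frac1{k^2}\sum_{0\le i,j<k}\int_{R\times Y}f_2(y)f_2(y_{|i-j|})\,d\lambda+o(1).\tag{3.2}$$

Fix $0\le m<k$. Split $R$ into finitely many full-height subrectangles $A$ on each of which $\Theta^m=\Phi_b$ and $x_m=\psi_ax$, with $a,b$ constant. Then $-a+ib\in\mathrm{Per}(Y)$. Put $\tau_A=\psi_{-ca}\phi_{cb}$. For almost every $(x,y)\in A\times Y$ we have $\tau_Ay\in C(y)$ and $f_2(y_m)=f_2(\tau_Ay)+o(1)$. Moreover,
$$\pi\tau_Ay=\pi y\iff\Lambda(\Theta^m(x,y))=\Lambda(x,y).$$

Fix $T$ and average along $\Phi_s$ for $|s|\le Te^{-t}/|c|$. For these $s$, the set $A$ is invariant and $\tau_A$ commutes with $\phi_{cs}$, up to sets of measure $o(1)$, by (2.1). Consequently
$$\int_{A\times Y}f_2(y)f_2(y_m)\,d\lambda\le\lambda\{q\in A\times Y:\Lambda(\Theta^mq)=\Lambda(q)\}+\int_{\{\pi\tau_Ay\ne\pi y\}}W_T\big(g_{-t}(Y;y,\tau_Ay)\big)\,d\mu(y)+o(1).$$

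By $\Theta$-invariance and Lemma 3.3, the first terms contribute at most $\varepsilon$ to (3.2). Lemma 3.4 controls the second terms. Thus
$$\limsup_{N\to\infty}\frac1N\int_0^NI(t)^2\,dt\le\varepsilon+C(R,k)\int W_T\,d\nu^{(2)}.$$
Let $T\to\infty$, using (3.1), and then let $\varepsilon\to0$. ∎

## 4. Approximate circle factors carry no mass

Fix $X$ without circle factor, let $\mathcal M$ be its orbit closure, and fix $f\in L^2(X)$ with $\|f\|\le1$.

Decompose each $n\in H^1(X,\mathbb Z)$ as $n^{\rm taut}+n^\perp$ along $\mathrm{Taut}(X)$ and its symplectic complement. This decomposition is the same on every $Y=gX$, and it is Hodge-orthogonal. If $n\ne0$, then $n^\perp\ne0$. Fix a base point $o$ and define
$$u_{n,Y}(x)=e\Big(\int_o^x\operatorname{harm}_Y(n)\Big),\qquad m_n(Y)=|\langle f,u_{n,Y}\rangle|^2,\qquad d_n(Y)=-\log|n^\perp|_Y,$$
where $\operatorname{harm}_Y$ denotes the harmonic representative. These quantities are understood as functions of $g$. Put
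$$\mathfrak m_\eta(Y)=\min\Big(1,\sum_{n\ne0,\ |n^\perp|_Y\le\eta}m_n(Y)\Big).$$

**Proposition 4.1.**
$$\inf_{\eta>0}\ \liminf_{N\to\infty}\frac1N\int_0^N\!\!\int_0^1\mathfrak m_\eta(g_th_sX)\,ds\,dt=0.$$

In this section all sums are over $n\ne0$. We first prove a Bessel inequality and a stability estimate.

**Lemma 4.2.** There is a constant $B$, depending only on the stratum, with the following property. For each $\varepsilon>0$ there are a relatively compact open set $\Omega\subset\mathcal M^{\rm reg}$, with $X\in\Omega$ and $\nu(\Omega)>1-\varepsilon$, and constants $D_0,C_0\ge1$, such that the following hold for $Y\in\Omega$ in the orbit of $X$.

(a) If $d_n(Y)\ge D_0$, then $n^\perp\in\mathbb V$.

(b) $\sum_{d_n(Y)\ge D_0}m_n(Y)\le B$.

(c) If $Y'=gY\in\Omega$, $\|g\|\le e^\ell$ and $D\ge D_0+2\ell$, then
$$\sum_{d_n(Y)\ge D}d_n(Y)\,|m_n(Y')-m_n(Y)|\le C_0e^{2\ell-D/2}.$$

*Proof.* We use the following observation twice. Suppose that functions $a_n$ satisfy $\sum|\langle F,a_n\rangle|^2\le b^2\|F\|^2$ for all $F$. Let $H$ be a linear map from a Euclidean space to bounded real functions, with $\|Hv\|_\infty\le A|v|$. If $0<|v_n|\le1/A$ for all $n$, then
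$$\Big(\sum_n|v_n|^{-2}\,\big|\langle F,a_n(e(Hv_n)-1)\rangle\big|^2\Big)^{1/2}\le CbA\|F\|,\tag{4.1}$$
where $C$ depends only on the dimension $p$ of the space. To see this, expand the exponential in the coordinates of $v_n$. There are $p^j$ monomials of degree $j\ge1$. Each contributes at most $(2\pi)^jbA\|F\|/j!$, by the assumed inequality applied to $F$ times a product of $j$ functions bounded by $A$.

Choose a compact $K\subset\mathcal M^{\rm reg}$ whose interior contains $X$ and has measure greater than $1-\varepsilon$. Surfaces in $K$ have triangulations with triangles in a compact family of shapes, and the number of triangles depends only on the stratum. Also, on $K$, the integral of $\operatorname{harm}_Y(v)$ along a path of length $l$ is at most $C_K(1+l)|v|_Y$ in absolute value.

By the Plancherel–Pólya inequality on a standard triangle and an affine change of variables, there is $R_K$ with the following property. For each of our triangles $\Delta$ and each $R_K$-separated family $k_n\in\mathbb R^2$, the functions $e(k_n\cdot z)1_\Delta$ satisfy a Bessel inequality with an absolute constant. Here we use $\operatorname{area}\Delta\le1$.

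Let $\Omega$ consist of the $Y\in\operatorname{int}K$ having no non-zero integer class $n$ with $|n^{\rm taut}|_Y\le R_K$ and $|n^\perp|_Y\le2\eta_0$. This set is open. For small $\eta_0$ it contains $X$ and, by Lemma 2.2, has measure greater than $1-\varepsilon$. Fix such an $\eta_0$, and take $D_0\ge-\log\eta_0$ large.

(a) Since $\mathbb V$ is rational, the integer classes outside $\mathbb V$ are at distance bounded below from $\mathbb V$, uniformly on $K$. The distance from $n$ to $\mathbb V$ is at most $|n^\perp|_Y$. So $n\in\mathbb V$, and hence $n^\perp\in\mathbb V$.

(b) Write $n^{\rm taut}=k_n\cdot(dx,dy)$. By the definition of $\Omega$, the vectors $k_n$ with $d_n(Y)\ge D_0$ are $R_K$-separated. On a triangle, $u_{n,Y}$ is a unit constant times $e(k_n\cdot z)\,e(Hn^\perp)$, where $Hv$ is the primitive of $\operatorname{harm}_Y(v)$ vanishing at a vertex. Apply (4.1) with $A=C_K$. For large $D_0$, the last factor at most doubles the Bessel bound. Summing over the triangles gives
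$$\sum_{d_n(Y)\ge D_0}|\langle F,u_{n,Y}\rangle|^2\le B\|F\|^2\quad\text{for every }F.$$

(c) Tautological classes have the same harmonic representatives on $Y$ and $Y'$. Hence $u_{n,Y'}=u_{n,Y}\,e(Hn^\perp)$, where now
$$Hv(x)=\int_o^x(\operatorname{harm}_{Y'}v-\operatorname{harm}_Yv),\qquad\|Hv\|_\infty\le C_Ke^{2\ell}|v|_Y.$$
By (4.1),
$$\sum_{d_n(Y)\ge D}e^{2d_n(Y)}|\langle f,u_{n,Y'}-u_{n,Y}\rangle|^2\le C_K'e^{4\ell}.$$
Together with (b) and $D\ge 2\ell$, this also bounds $\sum_{d_n(Y)\ge D}m_n(Y')$ by a constant depending on $K$. Now (c) follows from Cauchy–Schwarz and the bound $de^{-d}\le e^{-D/2}$ for $d\ge D$. ∎

*Proof of Proposition 4.1.* Suppose the infimum is $\alpha>0$. Fix $\varepsilon$ and $\Omega$ as in Lemma 4.2, then a large $D$, and then a much larger integer $N$. Constants $C$, and constants in $O(\cdot)$, depend only on the stratum. Put
$$\varepsilon_D=D^{-1}+C_0e^{-D/2}.$$

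**Step 1: an energy.** Let $\mathcal N=\{n\neq 0:d_n(X)\le10N\}$. The other classes are negligible up to time $N$. Indeed, if $Y=g_th_sX\in\Omega$ with $0\le t\le N$ and $0\le s\le1$, then (b) and (c) give
$$\sum_{n\notin\mathcal N}m_n(Y)\le\sum_{d_n(X)>10N}m_n(X)+C_0e^{2-3N}=o(1).\tag{4.2}$$

Let $w$ vanish on $(-\infty,D]$, with $w'$ increasing linearly from $0$ to $1$ on $[D,2D]$ and equal to $1$ afterwards. Define
$$E(Y)=\sum_{n\in\mathcal N}m_n(Y)\,w(d_n(Y))\ge0.$$
By (b) and dominated convergence, $E(X)=o(N)$.

**Step 2: increments of the energy.** Let $Y$ and $Y'=gY$ lie in $\Omega$, with $\|g\|\le e^\ell$ and $\ell\ge1$. Then $|d_n(Y')-d_n(Y)|\le\ell$. By (b), the classes with $d_n(Y)<D+4\ell$ contribute at most $5B\ell$ to $E(Y')$. By (b) and (c), the others contribute at most $B\ell+C_0e^{-D/2}$ to $E(Y')-E(Y)$. Hence
$$E(Y')-E(Y)\le C\ell.\tag{4.3}$$
It is important that $C$ does not depend on $\Omega$.

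Put $\gamma(Y,[v])=\log(|v|_{g_1Y}/|v|_Y)$. This is a continuous function on the projectivized Hodge bundle, bounded by $1$. If $Y$ and $g_1Y$ both lie in $\Omega$, then (b), (c) and $|w''|\le1/D$ give
$$E(g_1Y)-E(Y)=-\sum_{n\in\mathcal N}m_n(Y)\,w'(d_n(Y))\,\gamma(Y,[n^\perp])+O(\varepsilon_D).\tag{4.4}$$

**Step 3: a limit measure.** Writing $Y=g_th_sX$, define a measure on the projectivized Hodge bundle by
$$\rho=\frac1N\int_0^N\!\!\int_0^11_\Omega(Y)\sum_{n\in\mathcal N}m_n(Y)\,w'(d_n(Y))\,\delta_{(Y,[n^\perp])}\,ds\,dt.$$
By (F1), the distribution $\nu_N$ of $Y$ tends to $\nu$. So $\nu_N(\Omega^c)<\varepsilon$ for large $N$. The measure $\rho$ has four properties.

1. It is carried by $\mathbb P(\mathbb V)$, and its projection to $\mathcal M$ is at most $B\nu_N$.
2. Its mass is at least $\alpha-\varepsilon-o(1)$. This follows from (4.2) and the definition of $\alpha$, with $\eta=e^{-2D}$.
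3. For $|r|\le1$, it is invariant under $g_r$ and $h_r$ up to an error $O(\varepsilon+\varepsilon_D)+o(1)$ in total variation.
4. $\int\gamma\,d\rho\le O(\varepsilon+\varepsilon_D)+o(1)$.

For property 3, the identity $h_rg_th_s=g_th_{s+re^{-2t}}$ shows that the average over $(s,t)$ is asymptotically invariant. When a surface and its translate both lie in $\Omega$, their weights differ in total by $O(\varepsilon_D)$, by (b) and (c). The remaining parameters contribute $O(\varepsilon)+o(1)$.

For property 4, fix $s$ and $\tau\in[0,1)$, and consider the times $\tau,\tau+1,\dots,\tau+N-1$. Suppose that $Y\notin\Omega$ at exactly $b$ of them. Telescope $E$, starting at $X$ and passing through the visits to $\Omega$. Use (4.4) for visits one unit apart, and (4.3) for the initial step and all longer gaps. Since $E\ge0$, the sum over all visits of $\sum_nm_nw'(d_n)\gamma$ is at most
$$E(X)+C(b+1)+CN\varepsilon_D.$$
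Integrating in $s$ and $\tau$ and dividing by $N$ proves property 4.

Now let $\varepsilon\to0$, choosing $D$ and then $N$ large enough at each stage. Property 1 gives tightness. We obtain a non-zero finite measure $\rho_\infty$ on $\mathbb P(\mathbb V)$ that is invariant under all $g_t$ and $h_r$, has projection at most $B\nu$, and satisfies $\int\gamma\,d\rho_\infty\le0$.

**Step 4: contradiction.** Let
$$\chi(Y,[v])=\limsup_{t\to\infty}t^{-1}\log|v|_{g_tY}.$$
By Birkhoff's theorem, $\int\chi\,d\rho_\infty=\int\gamma\,d\rho_\infty\le0$. By (F3), $\chi\ne0$ almost everywhere. So $\chi<0$ on a set of positive measure.

The function $\chi$ is $g_t$-invariant, so by Mautner's lemma it is $h_r$-invariant as an element of $L^2(\rho_\infty)$. By Fubini, there is $(Y,[v])$ with $\chi(h_rY,[v])<0$ for almost every $r\in\mathbb R$. Equivalently, $\chi(r_\theta Y,[v])<0$ for almost every $\theta$. This contradicts (F4), after dividing by $t$ and applying Fatou's lemma. ∎

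## 5. From almost every surface to every surface

**Theorem 5.1.** If $(X,c)$ is admissible, then $h_sX$ is $c$-disjoint for almost every $s\in[0,1]$.

On a surface $Y$, let $V$ be the self-adjoint generator defined by $F\circ\phi_t=e(tV)F$, and let $\sigma_F$ be the spectral measure of $F$ for $V$. Call $F$ *$M$-regular* if $\|F\|=1$ and, for some $\zeta\in\mathbb R$,
$$\|F\circ\psi_h-F\|+\|F\circ\phi_h-e(\zeta h)F\|\le M|h|^{1/4}\qquad(|h|\le1).$$
No bound on $\zeta$ is assumed. By Lemma 2.1 applied to $|F|$, the functions $|F|^2$ are uniformly integrable when $M$ is fixed and $Y$ ranges over a compact set.

The first lemma says that near a $c$-disjoint surface, correlation forces an approximate spectral atom.

**Lemma 5.2.** Let $Y_0$ be $c$-disjoint and let $M,\kappa,S>0$. There is a neighbourhood of $Y_0$ on which the following holds. If $F,G$ are $M$-regular and $|\int F\otimes\bar G\,d\lambda|\ge\kappa$ for some $c$-joining $\lambda$, then $\sigma_F(I)\ge\kappa^2/25$ for some interval $I$ of length $e^{-S}$.

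*Proof.* Take a sequence of counterexamples on surfaces tending to $Y_0$; we omit the index. The joinings tend to $\mu\otimes\mu$.

Put $F'=F\min(1,A/|F|)$ and define $G'$ likewise. By uniform integrability, we can fix $A$ so that these differ from $F$ and $G$ by at most $\kappa/100$ in $L^2$. Truncation is $1$-Lipschitz and commutes with unit scalars, so it preserves the regularity inequality.

For fixed $t$, the functions $(F'\circ\phi_t)\overline{F'}$ are equicontinuous. Vertically, the phase $e(\zeta h)$ cancels. Horizontally, use (2.1). The same holds for $(G'\circ\phi_{ct})\overline{G'}$. By Lemma 2.1, each autocorrelation of $F'\otimes\overline{G'}$ under $\lambda$ differs by $o(1)$ from that under $\mu\otimes\mu$. With $T=e^S$ we obtain
$$\frac{\kappa^2}4\le\Big\|\frac1T\int_0^T(F'\otimes\overline{G'})\circ\Phi_t\,dt\Big\|_{L^2(\lambda)}^2=\iint\Big(\frac{\sin\pi T(x-cx')}{\pi T(x-cx')}\Big)^2d\sigma_{F'}(x)\,d\sigma_{G'}(x')+o(1).$$
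The double integral is at most $3\sup_{|I|=1/T}\sigma_{F'}(I)$. So eventually $\|1_I(V)F'\|\ge\kappa/4$ for some such $I$. Then $\|1_I(V)F\|\ge\kappa/5$, a contradiction. ∎

The next two lemmas turn an approximate atom into an approximate circle factor.

**Lemma 5.3.** Let $Y_k\to Y$. Suppose that unit vectors $P_k\in L^2(Y_k)$ and numbers $\xi_k$ satisfy
$$\sup_{|h|\le1}\big(\|P_k\circ\psi_h-P_k\|+\|P_k\circ\phi_h-e(\xi_kh)P_k\|\big)\to0.$$
Then, along a subsequence, there are integer classes $n_k$ and unit scalars $a_k$ with $|n_k^\perp|_{Y_k}\to0$ and $\|P_k-a_ku_{n_k,Y_k}\|\to0$.

*Proof.* Cover $Y$ by finitely many open discs $U_i$ with connected pairwise intersections, and take a subordinate Lipschitz partition of unity $\rho_i$. Let $y_{i,k}$ be a primitive of $\operatorname{Im}\omega_k$ on $U_i$.

The functions $P_k\,e(-\xi_ky_{i,k})$ are locally asymptotically translation invariant on $U_i\setminus\Sigma$, and $|P_k|^2$ is uniformly integrable by Lemma 2.1. So, along a subsequence, they converge in $L^2(U_i)$ to constants $b_i$. These constants have equal moduli, necessarily $1$. On a non-empty overlap, the constant $e(\xi_k(y_{i,k}-y_{j,k}))$ tends to $b_j/b_i$.

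Put $Q_k=\sum_j\rho_jb_j\,e(\xi_ky_{j,k})$. On $U_i$ this equals $b_ie(\xi_ky_{i,k})(1+o(1))$, where the $o(1)$ is in Lipschitz norm. Thus the circle-valued function $Q_k/|Q_k|$ is $o(1)$-close to $P_k$ in $L^2$. Its logarithmic differential, divided by $2\pi i$, is $\xi_k\operatorname{Im}\omega_k+o(1)$ in $L^2$.

Let $n_k$ be the integer class of this differential. Then $|n_k-\xi_k[\operatorname{Im}\omega_k]|_{Y_k}\to0$, so $|n_k^\perp|_{Y_k}\to0$. The differential differs from $\operatorname{harm}_{Y_k}(n_k)$ by an exact form whose $L^2$ norm tends to zero. The Poincaré inequality finishes the proof. ∎

**Lemma 5.4.** Given a compact set $K$ of surfaces and $M,a,\eta>0$, there is an integer $L_0$ with the following property, for every integer $S$. Let $F$ be $M$-regular on $Y\in K$, with $\sigma_F(I)\ge a$ for an interval $I$ of length $e^{-S}$. Then, for all but at most $L_0$ of the integers $\ell\in[1,S]$ with $g_\ell Y\in K$, some integer class $n$ satisfies
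$$|n^\perp|_{g_\ell Y}\le\eta,\qquad|\langle F,u_{n,g_\ell Y}\rangle|^2\ge a/4.$$

*Proof.* Let $\xi$ be the centre of $I$ and let $L$ be a large integer. All but at most $2L+2L^2$ integers $\ell\in[1,S]$ satisfy
$$L\le\ell\le S-L,\qquad\sigma_F\{x:e^{-\ell-L}<|x-\xi|\le e^{-\ell+L}\}\le1/L,$$
because each $x$ lies in at most $2L$ of these sets. We show that the conclusion holds for all such $\ell$ with $g_\ell Y\in K$, once $L$ is large in terms of $K,M,a,\eta$. If not, take counterexamples with $L\to\infty$.

Let $P$ be the spectral projection of $F$ to $\{|x-\xi|\le e^{-\ell-L}\}$. Then $\langle F,P\rangle=\|P\|^2\ge a$. With $T=e^{\ell-L/2}$, put
$$A=\frac1T\int_0^Te(-\xi t)\,F\circ\phi_t\,dt.$$
The spectral theorem and the choice of $\ell$ give $\|A-P\|\to0$.

Consider $|h|\le e^{-\ell}$ and $0\le t\le T$. By (2.1), the maps $\phi_t$ and $\psi_h$ of $Y$ commute outside a set of measure $O(e^{-L/2})$. Regularity and uniform integrability give $\sup_{|h|\le e^{-\ell}}\|A\circ\psi_h-A\|\to0$.

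So on $g_\ell Y$, the function $P$ is asymptotically invariant under horizontal translations of size at most $1$. Its vertical spectrum there lies within $e^{-L}$ of $e^\ell\xi$. Lemma 5.3, applied to $P/\|P\|$ along a subsequence, gives a contradiction. ∎

*Proof of Theorem 5.1.* Let $\mathcal M$ be the orbit closure of $X$, and fix a countable dense subset of $\mathcal L(X)$. By (F1), Proposition 4.1 and Fatou's lemma, almost every $s\in[0,1]$ has two properties. First, $Y_t=g_th_sX$ equidistributes for $\nu$. Second, for every $f$ in the countable set,
$$\inf_{\eta>0}\ \liminf_{N\to\infty}\frac1N\int_0^N\mathfrak m_\eta(Y_t)\,dt=0.\tag{5.1}$$

Fix such an $s$ and suppose that $h_sX$ has a non-product $c$-joining $\lambda$. It is also a $c$-joining on every $Y_t$. Choose $f,\tilde f$ in the countable set with
$$\kappa=\Big|\int f\otimes\tilde f\,d\lambda\Big|>0.$$

**Step 1: frequency localization.** Work on $Y_t$ with $t\ge0$. Fix a real $\beta\in C_c^\infty(-1,1)$ with $\int\beta^2=1$, and put
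$$F_\zeta=\beta(V-\zeta)f,\qquad G_\zeta=\beta(cV-\zeta)\tilde f.$$
The spectral theorem for $\Phi$ on $L^2(\lambda)$ gives
$$\int f\otimes\tilde f\,d\lambda=\int_{\mathbb R}J(\zeta)\,d\zeta,\qquad\text{where }J(\zeta)=\int F_\zeta\otimes\overline{G_\zeta}\,d\lambda.$$
Also, $\int\|F_\zeta\|^2d\zeta\le1$ and $\int\|G_\zeta\|^2d\zeta\le1$.

The function $f$ is bounded by $1$ and is $1$-Lipschitz along horizontal lines of $Y_t$. Plancherel's theorem in $\zeta$ and (2.1) give, for $|h|\le1$,
$$\int\|F_\zeta\circ\psi_h-F_\zeta\|^2d\zeta=\int|\hat\beta(\tau)|^2\,\|f\circ\phi_\tau\circ\psi_h-f\circ\phi_\tau\|^2d\tau\le C|h|.$$
The same holds for $G_\zeta$. Define
$$\mathcal D(\zeta)=\int_0^1\big(\|F_\zeta\circ\psi_h-F_\zeta\|^2+\|G_\zeta\circ\psi_h-G_\zeta\|^2\big)h^{-3/2}dh.$$
Then $\int\mathcal D\le C_1$, with $C_1$ independent of $t$. Let
$$Z=\Big\{\zeta:|J(\zeta)|>\frac\kappa8\big(\|F_\zeta\|^2+\|G_\zeta\|^2\big)+\frac{\kappa}{4C_1}\mathcal D(\zeta)\Big\}.$$
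The complement of $Z$ contributes at most $\kappa/2$ to $\int|J|$. Since $|J(\zeta)|\le\|F_\zeta\|\|G_\zeta\|$, Cauchy–Schwarz gives
$$\int_Z\|F_\zeta\|^2d\zeta\ge\kappa^2/4.\tag{5.2}$$

For $\zeta\in Z$, the two norms differ by a factor of at most $8/\kappa$, and $\mathcal D(\zeta)\le(4C_1/\kappa)\|F_\zeta\|\|G_\zeta\|$. The function $h\mapsto\|F_\zeta\circ\psi_h-F_\zeta\|$ is subadditive, so for $0<h\le1$,
$$\|F_\zeta\circ\psi_h-F_\zeta\|\le\frac2h\int_0^h\|F_\zeta\circ\psi_u-F_\zeta\|\,du\le2\mathcal D(\zeta)^{1/2}h^{1/4}.$$
The same holds for $G_\zeta$. Both functions have vertical spectrum in an interval of bounded length. Hence, for $\zeta\in Z$, their normalizations are $M$-regular with $M$ independent of $t$ and $\zeta$, and they have correlation at least $\kappa/4$.

**Step 2: correlation with approximate circle factors.** Fix a compact $K\subset\mathcal M$ with $\nu(\operatorname{int}K)>0.9$. Put $a=\kappa^2/400$ and let $\eta>0$. Take $L_0$ from Lemma 5.4 and set $S=4L_0$. By Theorem 3.1, the conclusion of Lemma 5.2 with parameters $M,\kappa/4,S$ holds on an open set $U$ of full $\nu$-measure.

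For $1\le\ell\le S$ define
$$\alpha_\ell(\zeta)=\sup\big\{|\langle F_\zeta,u_{n,Y_{t+\ell}}\rangle|:\ n\in H^1(X,\mathbb Z),\ |n^\perp|_{Y_{t+\ell}}\le\eta\big\}.$$
If $Y_t\in U\cap K$, then Lemmas 5.2 and 5.4 and (5.2) give
$$\sum_{\ell=1}^S\int\alpha_\ell(\zeta)^2d\zeta\ge\frac{a\kappa^2}{16}\Big(\#\{1\le\ell\le S:Y_{t+\ell}\in K\}-L_0\Big).\tag{5.3}$$

**Step 3: removing the localization.** Let $u=u_{n,Y_{t+\ell}}$ occur in this supremum. Let $\xi_n$ be the vertical component of $n^{\rm taut}$ in the coordinates of $Y_t$. Differentiating $u$ gives $\|(V-\xi_n)u\|\le e^{-\ell}\eta\le\eta$. Uniformly in $\xi$, we have
$$\Big|\frac{\beta(x-\zeta)-\beta(\xi-\zeta)}{x-\xi}\Big|\le\frac C{1+|x-\zeta|}.$$
Therefore
$$|\langle F_\zeta,u\rangle|\le|\beta(\xi_n-\zeta)|\,|\langle f,u\rangle|+C\eta\,\|(1+|V-\zeta|)^{-1}f\|.$$
Square this, bound the supremum of the first term by the sum over $n$, and integrate in $\zeta$. The class $n=0$ contributes nothing to that sum, because $f$ has mean zero. Since also $\alpha_\ell(\zeta)\le\|F_\zeta\|$, we obtain
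$$\int\alpha_\ell(\zeta)^2d\zeta\le2\,\mathfrak m_\eta(Y_{t+\ell})+C\eta^2.\tag{5.4}$$

**Step 4: averaging in $t$.** For each $\ell$, the times $t$ with $Y_t\in U\cap K$ and $Y_{t+\ell}\in K$ have lower density at least $0.8$. Since $0.8S-L_0\ge S/2$, inequalities (5.3) and (5.4) give
$$\liminf_{N\to\infty}\frac1N\int_0^N\mathfrak m_\eta(Y_t)\,dt\ge\frac{a\kappa^2}{64}-C\eta^2.$$
The constants $a,\kappa,C$ do not depend on $\eta$, and $\mathfrak m_\eta$ is non-decreasing in $\eta$. This contradicts (5.1). ∎

## 6. Proofs of the main theorems, and applications

**Proof of Theorems A and C.** The vertical flow on $h_sX$ is a constant-speed flow on $X$ in the direction $(-s,1)$. Applying Theorem 5.1 to finitely many rotations of $X$ proves Theorem C. Together with (F2), it also proves (3)⇒(2) in Theorem A. The implication (2)⇒(1) is trivial.

If (3) fails, then in every direction the flow has a non-trivial factor isomorphic to its own inverse. This factor is either a linear flow on a circle, possibly of speed zero, or the flow on a symmetric surface. Flows with a common non-trivial factor are not disjoint, so (1) fails. ∎

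To verify (3) we use the following observation.

**Lemma 6.1.** Suppose $X$ has genus at least two, is not hyperelliptic, and has injective period map $H_1(X,\mathbb Z)\to\mathbb C$. Then $X$ covers no symmetric surface.

*Proof.* A translation covering with source $X$ is injective on homology, so it does not lower the genus. By Riemann–Hurwitz it is an isomorphism. An automorphism negating $\omega$ acts as $-1$ on homology, so it would be a hyperelliptic involution. ∎

**Proof of Theorem B.** Theorem 3.1 with $c=-1$ gives full measure, and hence density. The $G_\delta$ property was shown in Section 2. Disjointness from the inverse implies weak mixing, since a non-constant eigenfunction gives a common factor.

Now consider a non-hyperelliptic component. Almost every surface in it has injective period map and no circle factor, since each failure is a countable union of proper polynomial conditions in period coordinates.

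If a surface is hyperelliptic, then $\omega$ lies in the $(-1)$-eigenspace of the involution on $H^1(X,\Sigma;\mathbb C)$. This eigenspace is proper unless $\Sigma$ is a single orbit of the involution, and that case defines the hyperelliptic components. So almost every surface is non-hyperelliptic, and Lemma 6.1 shows that it satisfies (3). ∎

**Corollary 6.2.** Consider a scalene triangle whose angles are integer multiples of $\pi/p$, with $p$ prime; for example, $(\pi/7,2\pi/7,4\pi/7)$. On almost every invariant surface, its billiard flow is disjoint from its inverse.

*Proof.* Necessarily $p\ge7$. The unfolding $X$ has genus $(p-1)/2$. It has a rotation of order $p$ whose quotient is the doubled triangle, a sphere. So $H_1(X,\mathbb Q)$ is one-dimensional over $\mathbb Q(e(1/p))$. The period map is non-zero and linear over this field, hence injective.

A non-zero integer class in $\mathrm{Taut}(X)$, together with its rotate, would span $\mathrm{Taut}(X)$. The periods would then have rank $2<p-1$. So there is no circle factor.

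A hyperelliptic involution would commute with the rotation and descend to an orientation-preserving isometry of the doubled triangle. The three cone angles are distinct, so this isometry would be the identity. The involution would then lie in a group of odd order, which is impossible. Apply Lemma 6.1 and Theorem A. ∎

Möbius orthogonality is known for almost every interval exchange [KLR]. Theorem C yields it on each individual surface without circle factor.

**Corollary 6.3.** Suppose $X$ has no circle factor. For almost every $\theta$,
$$\frac1N\sum_{n\le N}f(\phi^\theta_{n\tau}x)\,\mathbf u(n)\to0$$
for every $\tau>0$, every $x$ with infinite forward orbit, every continuous $f$ of mean zero, and every multiplicative function $\mathbf u$ with $|\mathbf u|\le1$.

*Proof.* Take $\theta$ satisfying (F2) and satisfying Theorem C for all positive rational $c\ne1$. Let $p\ne q$ be primes and put $T_t=\phi^\theta_{pt}\times\phi^\theta_{qt}$. Let $\rho$ be a limit of the empirical measures of the sequence $T_{n\tau}(x,x)$.

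The continuous orbit of $x$ equidistributes. So each coordinate of this sequence visits the $r$-neighbourhood of a compact separatrix segment with frequency $O(r)$. Thus each $T_t$ is continuous $\rho$-almost everywhere. It follows that $\rho$ is $T_\tau$-invariant and that $\tau^{-1}\int_0^\tau(T_t)_*\rho\,dt$ is a joining. This joining equals $\mu\otimes\mu$.

By weak mixing, $\mu\otimes\mu$ is ergodic for $T_\tau$, so extremality gives $\rho=\mu\otimes\mu$. Hence
$$\frac1N\sum_{n\le N}f(\phi^\theta_{pn\tau}x)\,\overline{f(\phi^\theta_{qn\tau}x)}\to0$$
for all distinct primes $p,q$. By the Kátai–Bourgain–Sarnak–Ziegler criterion [Ka, BSZ], this implies the claim. ∎
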